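\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cM{\mathcal M}
\begin{document}

\title{Quantum integrability and higher order symmetries on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kozlov and Denisova conjectured that a geodesic flow on the two-torus with an
extra constant of the motion polynomial in the momenta always has one of degree
at most two, and they proved this for a special class of metrics. We prove the
quantum form of the conjecture for all smooth metrics and all orders. If the
Laplacian commutes with a differential operator that is not a polynomial in it,
then the variables separate, and all symmetries are generated by those of order
at most two. This determines which polynomial constants on the torus can be
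quantized. A similar result holds for Schr\"odinger operators that are
integrable for uncountably many values of Planck's constant.
\end{abstract}

\section{Introduction}

Kozlov and Denisova \cite{KD} studied geodesic flows on the two-torus. In
conformal coordinates the torus is the quotient of the plane by a lattice, the
metric is $\Lambda(dx^2+dy^2)$ with $\Lambda$ smooth, positive and periodic, and
the quantum Hamiltonian is
\be\label{ham}
H=-\frac1{\Lambda(x,y)}(\partial_x^2+\partial_y^2).
\ee
The metric is of Liouville type if, after a rotation of the axes,
$\Lambda=\lambda_1(x)+\lambda_2(y)$. In that case $H$ commutes with
\be\label{J}
J=\partial_y^2+\lambda_2(y)H,
\ee
see \cite{KMS,MT}. It was conjectured in \cite{KD,BKF} that no other metric has
an extra polynomial constant of the motion. The published results concern
special metrics, such as trigonometric polynomials $\Lambda$ \cite{KD}, or low
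degrees \cite{BM}. They are surveyed by Bolsinov, Matveev, Miranda and
Tabachnikov \cite[Section 3.1]{BMMT}, who also ask for which metrics the
polynomial constants are symbols of operators commuting with $H$
\cite[Problem 7.11]{BMMT}. Higher order quantum symmetries have been classified
for certain potentials in flat space \cite{Osh}. We know of no earlier result
covering arbitrary metrics and arbitrary order.

Let $\cA$ be the algebra of differential operators with smooth coefficients on
the torus that commute with $H$. We will prove that, {\it after a rotation of
the axes,}
\be\label{main}
\cA=\begin{cases}
\mathbb C[\partial_x,\partial_y]&\text{if $\Lambda$ is constant},\\
\mathbb C[H,\partial_y]&\text{if $\Lambda=\lambda_1(x)$ is nonconstant},\\
\mathbb C[H,J]&\text{if $\Lambda=\lambda_1(x)+\lambda_2(y)$, both nonconstant},\\
\mathbb C[H]&\text{if the metric is not of Liouville type}.
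\end{cases}
\ee
The proof neither uses nor decides the classical conjecture. It rests on the
expansion of a symmetry about zero energy, where the Schr\"odinger equation is
Laplace's equation whatever the metric.

We first derive conditions on the Fourier coefficients of $\Lambda$. We apply
them to Liouville metrics and then to the general metric. After that we treat
the operators
\be\label{pot}
H_\hbar=\hbar^2H+V(x,y).
\ee

\section{Conditions for a symmetry}

We write the vectors of the dual lattice $\Gamma$ as complex numbers, scaled so
that $|a|\ge1$ for $a\ne0$, and set
\[
e_a=e^{i(x\re a+y\im a)},\qquad \Lambda=\sum_{a\in\Gamma}\Lambda_ae_a,\qquad
S=\{a\ne0:\Lambda_a\ne0\}.
\]
Since $\Lambda$ is real, $\Lambda_{-a}=\overline{\Lambda_a}$. The metric is of
Liouville type exactly when $S$ lies on two orthogonal lines through the origin.
Put
\[
D_1=-i(\partial_x-i\partial_y),\quad D_2=-i(\partial_x+i\partial_y),\quad
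L_E=D_1D_2-E\Lambda=\Lambda(H-E).
\]
Then $D_1e_a=\bar ae_a$ and $D_2e_a=ae_a$.

Call an operator {\it reduced} if it has the form
$P=c_0+\sum_{l\ge1}(c_lD_1^l+c_{-l}D_2^l)$ with periodic coefficients. Modulo
operators $RL_E$, every operator is congruent to a unique reduced one. We say
that $P$ is a {\it symmetry at level $E$} if $L_EP\equiv0$. Reducing $L_EP$ and
taking the coefficients of $D_1^{l+1}$ and $D_2^{l+1}$, we find for $l\ge0$
\be\label{tri}
D_2c_l=-D_1D_2c_{l+1}+E(\cdots),\qquad D_1c_{-l}=-D_1D_2c_{-l-1}+E(\cdots).
\ee
The omitted terms involve only the $c_j$, respectively $c_{-j}$, with $j>l$.
They are linear in these functions and their derivatives, with derivatives of
$\Lambda$ as coefficients.

Any operator can be written uniquely as $Q=\sum Q_jH^j$ with the $Q_j$ reduced.
Put $Q(E)=\sum E^jQ_j$. Then $\Lambda[H,Q]\equiv L_EQ(E)$, so $Q\in\cA$ exactly
when
\be\label{inter}
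L_EQ(E)=Q'(E)L_E
\ee
with $Q'(E)$ polynomial in $E$. At $E=0$, descending induction in (\ref{tri})
and Liouville's theorem show that all coefficients are constant, as in
Kolokoltsov's classical argument \cite{Kol}. Thus
\[
Q'(0)=Q_0=c+A(D_1)+B(D_2)
\]
for polynomials $A,B$ with $A(0)=B(0)=0$. If $Q\in\cA$ has $Q_0=0$, then $Q=RH$
where $R\in\cA$ has lower order. In particular, $\cA=\mathbb C[H]$ if $Q_0$ is
a constant for every $Q\in\cA$.

For $m\in\Gamma\setminus\{0\}$ define
\[
\tau_n(m)=\sum\frac{\Lambda_{a_1}\cdots\Lambda_{a_n}}
{\prod_{l=1}^{n-1}s_l(\bar s_l-\bar m)},\qquad s_l=a_1+\dots+a_l ,
\]
where the sum is over $s_n=m$ and $s_1,\dots,s_{n-1}\notin\{0,m\}$. We claim
that {\it if $Q\in\cA$ and $A(-\bar m)\ne B(m)$, then for all $n\ge1$}
\be\label{cond}
|\tau_n(m)|\le C_n\sum_{1\le j<n}\ \sum_{a_1+\dots+a_j=m}
|\Lambda_{a_1}\cdots\Lambda_{a_j}|,
\ee
{\it with $C_n$ independent of $m$.}

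To see this we use the reduction to two modes familiar from the theory of Fermi
curves; compare \cite{FKT}. For $|\xi|,|\zeta|\le\frac12$ let $\chi$ be the
exponential with $D_1\chi=(\xi-\bar m)\chi$ and $D_2\chi=\zeta\chi$. Consider
smooth functions $\psi=\chi\sum\psi_se_s$. On the mode $s$ the operator $D_1D_2$
is multiplication by
\[
d_s=(\bar s-\bar m+\xi)(s+\zeta),
\]
and $|d_s|\ge\frac14$ for $s\ne0,m$. So for $|E|\le E_0$, with $E_0$ independent
of $m$, the block of $L_E$ on the modes $s\ne0,m$ is invertible by a Neumann
series in $\ell^1$. Hence for $j\in\{0,m\}$ there is a unique $\psi^j$ with
$\psi^j_i=\delta_{ij}$ for $i\in\{0,m\}$ such that $L_E\psi^j$ contains only
these two modes. It is smooth by ellipticity. Write
$(L_E\psi^j)_i=d_j\delta_{ij}-T_{ij}$. The $T_{ij}$ are holomorphic in
$\xi,\zeta,E$ and are $O(E)$ uniformly in $m$. In particular
\be\label{T}
T_{m0}=\sum_{n\ge1}E^n\sum
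\frac{\Lambda_{a_1}\cdots\Lambda_{a_n}}{d_{s_1}\cdots d_{s_{n-1}}},
\ee
the inner sum being as in $\tau_n(m)$.

After a uniform decrease of $E_0$, the contraction principle solves
\[
\xi=\frac{T_{mm}}{m+\zeta},\qquad \zeta=\frac{T_{00}}{\xi-\bar m}
\]
for holomorphic functions $\xi(E),\zeta(E)$ vanishing at $E=0$. With this choice
$L_E\psi^0=-T_{m0}\chi e_m$ and $L_E\psi^m=-T_{0m}\chi$. Every $F$ in our class
is uniquely of the form $L_E\phi+\chi(F^0+F^me_m)$ with $\phi_0=\phi_m=0$, and
$(L_E\psi)^m=-T_{m0}\psi_0$ for all $\psi$. Applying (\ref{inter}) to $\psi^0$
gives
\[
T_{m0}\left[(Q(E)\psi^0)_0-(Q'(E)\chi e_m)^m\right]=0 .
\]
As $E\to0$ the bracket tends to $A(-\bar m)-B(m)\neq0$, so $T_{m0}$ vanishes
identically. The Taylor coefficients in $E$ of $1/(d_{s_1}\cdots d_{s_{j-1}})$
are bounded uniformly in $m$ and the $s_l$, by Cauchy's estimate. The
coefficient of $E^n$ in (\ref{T}) now gives (\ref{cond}).

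The cases $n=1,2$ say that, whenever $A(-\bar m)\ne B(m)$,
\be\label{quad}
\Lambda_m=0,\qquad
\sum_{\substack{a+b=m\\ a,b\in S}}\frac{a\cdot b}{|a|^2|b|^2}\Lambda_a\Lambda_b=0,
\qquad a\cdot b=\re(a\bar b).
\ee
The second relation resembles the functional equation for ground states of
product type \cite{Cal}.

\section{Liouville metrics}

We begin with the separable case. The operator $\partial_y^2+E\lambda_2$
commutes with $L_E$, so $J\in\cA$. Let $Q\in\cA$, and suppose that $\lambda_1$
is nonconstant. Then
\be\label{AB}
A(-t)=B(t)\quad\text{for all }t .
\ee
If $S$ has infinitely many points on the real axis, this follows from
(\ref{quad}). Otherwise let $a$ be the largest such point. For $m=na$ the right
side of (\ref{cond}) is zero, while $\tau_n(m)$ consists of one nonzero term.
So (\ref{AB}) holds at every $t=na$, and hence identically.

Modulo $L_0$ we therefore have
\[
Q\equiv c+B(-D_1)+B(D_2)\equiv c+B(2\partial_y).
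\]
If $\lambda_2$ is constant, we subtract $c+B(2\partial_y)$ from $Q$ and cancel a
factor $H$ on the right. If $\lambda_2$ is nonconstant, the same argument on the
imaginary axis gives $A(it)=B(it)$, so $B$ is even. Since
$J^n\equiv\partial_y^{2n}$, we can then subtract a polynomial in $J$. If
$\Lambda$ is constant we subtract $Q_0$. In each case the order drops, and
induction gives the first three lines of (\ref{main}).

\section{The general metric}

We come to the last line of (\ref{main}). Suppose that the metric is not of
Liouville type and that some $Q\in\cA$ has $Q_0$ nonconstant. We will reach a
contradiction in four steps.

Complex conjugation preserves $\cA$, and so does the transpose
$Q^t=\Lambda^{-1}Q^T\Lambda$, where $T$ is the flat transpose. If $Q=Q_0+RL_0$,
then $[H,Q]=0$ gives $\Lambda Q\Lambda^{-1}=Q_0+L_0R$, and hence
$(Q^t)_0=Q_0^T$. We may therefore assume that $Q_0$ is real and is either even
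or odd. Then $A(-\bar m)=\overline{B(m)}$, and (\ref{cond}), (\ref{quad}) hold
off the curve
\[
\cC=\{m\in\mathbb C:\im B(m)=0\}\supset S .
\]
This is a centrally symmetric curve of degree $k=\deg B\ge1$. It has $k$
distinct real asymptotes, all through the origin. Its irreducible components
have disjoint sets of points at infinity, so each of them is centrally
symmetric. In particular any line contained in $\cC$ passes through the origin.

\medskip\noindent
{\it Step 1. The set $S$ lies on finitely many lines through the origin.}

Let $Z$ be the set of lattice points of $\cC$ that are on no line contained in
$\cC$. Suppose that $S\cap Z$ is infinite. By Siegel's theorem \cite{Sie}, an
irreducible plane curve with infinitely many integer points has at most two
points at infinity. So all but finitely many points of $Z$ lie on hyperbolas
$F(m)={\rm const}\ne0$. Here $F$ is an integral quadratic form on $\Gamma$. It
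has no nontrivial zero, since otherwise it would factor over $\mathbb Q$ and the
hyperbola would have only finitely many lattice points.

Two distant points $a\ne a'$ of $Z$ near the same asymptotic ray are within
$O(1/|a|)$ of it when their moduli are comparable. Then
$1\le|F(a-a')|\le C|a-a'|/|a|$. Hence, for some $\delta>0$,
\be\label{sep}
|a-a'|\ge\delta\max(|a|,|a'|)\qquad(a\ne a'\text{ in }Z).
\ee
Thus an annulus with a given ratio of radii contains boundedly many points of
$Z$. Also, any line contains at most $k$ points of $Z$.

Any two lines in $\cC$ are now orthogonal. Indeed, if two of them met at an
angle $\theta\ne\pi/2$, every exponent $j$ occurring in $B$ would satisfy
$j\theta\in\pi\mathbb Z$. The exponents $k-1$ and $k-2$ would then be absent.
So $\cC$ would approach its asymptotes at the rate $O(|m|^{-2})$, which a
hyperbola does not.

Fix a large finite set of points $b\in S\cap Z$, and take $a\in S\cap Z$ much
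larger than all of them. Then $m=a+b$ is not in $Z$, by (\ref{sep}). It is on no
line of $\cC$, because its direction is close to an asymptote of a hyperbola. So
(\ref{quad}) applies. Consider a nonzero term $m=a'+b'$ with
$\{a',b'\}\neq\{a,b\}$. The points $a',b'$ cannot both be on lines of $\cC$,
and two cases remain.

If $a',b'\in Z$, then (\ref{sep}) applied to $a',-b'$ bounds both by $C|a|$. One
of them, say $a'$, has modulus at least $|a|/3$. Then (\ref{sep}) applied to
$a,a'$ gives $|b'|\ge\delta|a|/2$. There are boundedly many such pairs, and each
determines $b$.

If $a'$ is on a line of $\cC$ and $b'\in Z$, then $b'$ and $m$ have the same
component normal to that line. So $|b'|$ is comparable to $|a|$. There are
boundedly many such $b'$, and each leaves at most $k$ choices of $b$.

These bounds do not depend on the chosen finite set, and at most $k$ points $b$
are orthogonal to $a$. So for some $b$ the sum in (\ref{quad}) reduces to the
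nonzero contribution of $\{a,b\}$. This is impossible, and Step 1 follows.

\medskip
Let $\ell$ be one of the $N$ lines through the origin that meet $S$, and rotate
it to the real axis. Since the metric is not of Liouville type, $S$ has a point
with nonzero real and imaginary parts. Also $|\re b|\le\kappa|b|$ on
$S\setminus\ell$, for some $\kappa<1$.

The imaginary parts of $\Gamma$ form a discrete group. For $q\ne0$ in this group
let $X_q$ be the set of real parts of the lattice points of $\cC$ with imaginary
part $q$. From the asymptotes of $\cC$ we see that
\be\label{Xq}
\#X_q\le k,\qquad |\mu|\le C|q|,\qquad|\mu-\mu'|\ge c|q|
\qquad(\mu\ne\mu'\text{ in }X_q).
\ee
Write $\Lambda=v(x)+U(x,y)$ with $U=\sum_{b\in S\setminus\ell}\Lambda_be_b$, and
set
\[
f=\sum_{a\in S\cap\ell}\frac{\Lambda_a}ae^{iax},\qquad
h_q=\sum_{b\in S,\ \im b=q}\frac{\re b}{|b|^2}\Lambda_be^{ix\re b},
\]
\[
\rho_q=\sum_{\substack{b,b'\in S\setminus\ell\\ \im(b+b')=q}}
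\frac{b\cdot b'}{|b|^2|b'|^2}\Lambda_b\Lambda_{b'}e^{ix\re(b+b')}.
\]
Then $v=\Lambda_0-if'$, and $h_q\ne0$ for some $q$. The relations (\ref{quad})
with $\im m=q$ become
\be\label{basic}
2fh_q+\rho_q=t_q,
\ee
where $t_q$ is a trigonometric polynomial with frequencies in $X_q$.

\medskip\noindent
{\it Step 2. The sum $\cM(r)=\sum_{a\in S}|\Lambda_a|e^{r|a|}$ is finite for
some $r>0$.}

For each $\ell$ fix $q$ with $h_q\ne0$. Up to a monomial, $h_q$ is a product of
at most $d$ factors $1-\nu e^{i\omega x}$, where
$\Gamma\cap\ell=\omega\mathbb Z$ and $d$ is chosen to serve for all $\ell$. Use
the bounded submultiplicative weight $W(\mu)=e^{s\min(|\mu|,T)}$ and the norms
\[
|F|_j=\sum_\mu(1+|\mu|)^jW(\mu)|F_\mu| .
\]
For small $s$, division by a factor with $|\nu|\ne1$ is bounded in these norms.
If $|\nu|=1$ and $G=(1-\nu e^{i\omega x})F$ with $F$ smooth, then
$|F_\mu|\le\sum_{|\mu'|\ge|\mu|}|G_{\mu'}|$, so $|F|_j\le C|G|_{j+1}$. Hence,
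uniformly in $T$ and small $s$,
\[
Y(s):=\sum_{a\in S}|a|^{d+2}W(a)|\Lambda_a|
\le\sum_\ell|f|_{d+3}\le C\sum_\ell|t_q-\rho_q|_{2d+3}.
\]
In each term of $\rho_q$ the moduli $|b|,|b'|$ are comparable. The frequency
$\mu$ of that term therefore satisfies $1+|\mu|\le C\min(|b|,|b'|)$. For large
$R$, the frequencies $|\mu|\ge R$ contribute at most $C_2Y^2/R$. When
$s\le1/R$, the remaining frequencies contribute at most a constant
$C_1\ge Y(0)$, independent of $R$. So
\[
Y\le C_1+C_2Y^2/R .
\]
For $R>4C_1C_2$ the continuous function $Y(s)$ cannot take the value $2C_1$ on
$[0,1/R]$. Thus $Y(1/R)<2C_1$, and we let $T\to\infty$.

\medskip\noindent
{\it Step 3. The sum $\cM(r)$ is finite for all $r$.}

Suppose that $r_0=\sup\{r:\cM(r)<\infty\}$ is finite. Each $\rho_q$ is
holomorphic for $|\im x|<r_0/\kappa$. By (\ref{basic}), each $f$ is meromorphic
in that strip. So for some $\ell$ the function $f$ has a pole at a point $x_0$
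with $\im x_0=r_0$, and $v$ has poles of order $p\ge2$ at $x_0$ and $\bar x_0$.
We show that each pole is a mirror for $U$. For inverse square potentials with
generic couplings, a result of this kind is due to Taniguchi \cite{Tan}.

The function $U$ is holomorphic for $\kappa|\im x|+|\im y|<r_0$. Let $\Omega$ be
the part of this tube where $|\im x|<r_0$. It is convex, and $\Lambda$ is
holomorphic on it. Put $z=x+iy$, $w=x-iy$ and $X=x-x_0$. Let $\mathcal R$ be the
ring of polynomials in $X^{-1}$ and $\log X$ whose coefficients are holomorphic
near $(x_0,0)$.

The coefficients of $Q(E)$ extend to $\Omega$, and near $(x_0,0)$ they belong to
$\mathcal R[E]$. This follows by descending induction in (\ref{tri}). Suppose
that $\partial_{\bar z}c=F$ on the real plane, where $F$ has these two
properties. Then
\[
c(z,w)=c(z,\bar z)+\int_{\bar z}^wF(z,w')\,dw'
\]
is holomorphic on $\Omega$. Integration in $X$ at fixed $z$ gives a local
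primitive of $F$ in $\mathcal R[E]$. This primitive differs from $c$ by a
function of $z$ alone. That function is holomorphic near $z=x_0$, because the
line $z=x_0$ enters $\Omega$ arbitrarily near $(x_0,0)$. The equations with
$D_1$ are treated in the same way.

Now write $L_E=-\partial_x^2+M$ with $M=-\partial_y^2-E\Lambda$, and
$Q(E)\equiv\alpha+\beta\partial_x$, where $\alpha,\beta$ are differential
operators in $y$. With $\gamma=\alpha+\frac12\beta_x$ and $\{\cdot,\cdot\}$ the
anticommutator, (\ref{inter}) becomes
\be\label{bg}
2\gamma_x=[M,\beta],\qquad
-\tfrac12\beta_{xxx}+\{M,\beta_x\}+\tfrac12\{M_x,\beta\}=[M,\gamma].
\ee
Suppose that the lowest power of $X$ in $\beta$ is $X^e$ with $e\le0$. Let
$X^e(\log X)^j\beta_*$ be the term with the highest accompanying power of the
logarithm. Since $v$ drops out of the commutators, $\gamma$ and $[M,\gamma]$
contain no power of $X$ below $X^e$. If $v=v_0X^{-p}+\cdots$, the coefficient of
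$X^{e-p-1}(\log X)^j$ on the left of the second equation is
\[
\left[Ev_0(p-2e)-\tfrac12e(e-1)(e-2)\delta_{p2}\right]\beta_* .
\]
This is a nonzero polynomial in $E$, a contradiction. Hence $\beta\to0$ as
$x\to x_0$, for $y$ near $0$. The same holds at $\bar x_0$.

The terms of order $E^0$ in $\beta$ and $\gamma$ have constant coefficients. So
$\beta^{(0)}=0$ and $\gamma^{(0)}=G(-i\partial_y)$, where the polynomial $G$ is
nonconstant because $Q_0$ is. For the terms of order $E$ write
$\beta^{(1)}e^{i\eta y}=\sum_b\beta_be_be^{i\eta y}$, and similarly for
$\gamma^{(1)}$, with $\eta$ real and generic. For $b=\mu+iq$ and
$\sigma=2\eta+q$, the equations (\ref{bg}) read
\[
2i\mu\gamma_b=q\sigma\beta_b,\qquad
\tfrac{i\mu}2(\mu^2+q^2+\sigma^2)\beta_b
=q\sigma\gamma_b+\Lambda_b\,[G(\eta+q)-G(\eta)] .
\]
Thus for $b\ne0$
\[
\beta_b=\frac{-2i\mu\Lambda_b\,[G(\eta+q)-G(\eta)]}{|b|^2(\mu^2+\sigma^2)} .
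\]
This vanishes for $b\in\ell$. So the series converges at $x=x_0$ to an analytic
function of $y$, which must be zero. For each $q\ne0$ we obtain
\[
\sum_{\mu\in X_q}\frac{\mu\,\Lambda_{\mu+iq}\,e^{i\mu x_0}}
{(\mu^2+q^2)(\mu^2+\sigma^2)}=0
\]
identically in $\sigma$. The residues give
\[
\Lambda_{\mu+iq}\,e^{i\mu x_0}=\Lambda_{-\mu+iq}\,e^{-i\mu x_0},\qquad\mu,q\ne0 .
\]
The same relation holds with $\bar x_0$ in place of $x_0$. Comparing moduli, we
find $\Lambda_{\mu+iq}=0$ for all $\mu,q\ne0$. The metric would then be of
Liouville type, contrary to assumption.

\medskip\noindent
{\it Step 4. The sum $\cM(r)$ cannot be finite for all $r$.}

For trigonometric polynomials one can argue with a vertex of the Newton polygon,
as Kozlov and Treshchev do \cite{KT}. We produce an approximate vertex instead.
Fix a large number $K$. The constants $c,C$ below do not depend on $K$ or $r$.
Let $r\to\infty$ along a sequence for which the same line $\ell$ contributes at
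least $\cM(r-1)/N$ to $\cM(r-1)$. For $\tau\in[r,r+K]$ use the submultiplicative
norms
\[
\Big\|\sum F_be_b\Big\|_\tau=\sum|F_b|e^{\tau\re b},
\]
and likewise for functions of $x$ alone. Since $\Lambda$ is real,
$\|v\|_\tau\ge\|f\|_\tau\ge\cM(r-1)/2N$, and $\|U\|_\tau$ increases with $\tau$.

Let $b^*\in S\setminus\ell$ maximize $|b|^2|\Lambda_b|e^{(r+K)\re b}$. This
maximum tends to infinity, so $\re b^*>0$ for large $r$. Put
\[
q=\im b^*,\qquad u=|\Lambda_{b^*}|e^{(r+K)\re b^*},\qquad
U_q=\sum_{\im b=q}\Lambda_be_b .
\]
Write $\lesssim$ for an inequality up to a factor $e^{C_K|q|}$, with $C_K$
independent of $r$. By Step 1, $\sum_S|b|^{-2}<\infty$. With (\ref{Xq}) this
gives
\be\label{size}
1\lesssim u,\qquad \|U\|_\tau\lesssim u\lesssim\|h_q\|_\tau\le\|U_q\|_\tau,\qquad
\|\rho_q\|_\tau\lesssim u^2 .
\ee
Moreover, for every constant $C'$,
\be\label{small}
e^{C'|q|}u\le\cM(\kappa(r+K)+C')=o(\|f\|_\tau).
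\ee

Each of $U_q,h_q,t_q$ has at most $k$ terms. The logarithm of the ratio of the
norms of two terms is linear in $\tau$, with slope at least $c|q|$ in absolute
value. Choose $\tau_0$ at distance at least $K/6k^2$ from the zeros of all these
linear functions and from the ends of $[r,r+K]$. Then for $|\tau-\tau_0|\le1$
each of the three sums equals its largest term times $1+O(\epsilon)$ in norm,
where
\[
\epsilon=e^{-cK|q|}.
\]
Let $\Lambda_be_b$ be the largest term of $U_q$. We have $\re b>0$ for large
$r$. Indeed, the terms with $\re b\le0$ are $O(e^{-C'|q|})$ for every $C'$,
whereas $|b^*|^2u\lesssim\|U_q\|_\tau$ and $|b^*|^2u\to\infty$.

By (\ref{size}) and (\ref{small}), $\|\rho_q\|_\tau=o(\epsilon)\|fh_q\|_\tau$.
Dividing (\ref{basic}) by $h_q$ gives
\[
f=a^{-1}\Lambda_ae^{iax}(1+O(\epsilon)),\qquad|\tau-\tau_0|\le1 .
\]
Here $a$ is a difference of two elements of $X_q$, and $a>0$ because
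$\|f\|_\tau\to\infty$. We pass to $v=\Lambda_0-if'$ using
$|a'|\le a+e^{|a'-a|}$ and the estimates at $\tau_0\pm1$. The term $\Lambda_0$
is negligible by (\ref{size}) and (\ref{small}). Thus in the norm
$\|\cdot\|=\|\cdot\|_{\tau_0}$,
\be\label{dom}
v=\Lambda_ae_a(1+O(\epsilon)),\qquad U_q=\Lambda_be_b(1+O(\epsilon)).
\ee

By (\ref{Xq}) there is an $n$ with $1\le n\le k+1$ such that
$m=na+b\notin\cC$. Take (\ref{cond}) for $\tau_{n+1}(m)$ and multiply it by
$e^{\tau_0\re m}$. All denominators have modulus at least one, and every term
contains a coefficient of $U$. The terms with at most $n$ factors, together with
those having at least two factors from $U$, contribute at most
\[
C\|v\|^{n-1}(\|U\|+\|U\|^2)=o(\epsilon)\|v\|^n\|U_q\| .
\]
The other terms have $n$ factors from $v$ and one from $U_q$. By (\ref{dom}), up
to an error $O(\epsilon)\|v\|^n\|U_q\|$, they reduce to the $n+1$ orderings of
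$a,\dots,a,b$. So the coefficient $\Theta$ of $\Lambda_a^n\Lambda_b$ in
$\tau_{n+1}(m)$ satisfies $|\Theta|\le C\epsilon$. On the other hand, with
$\theta=b/a$ and $(\theta)_j$ the rising factorial, the Chu--Vandermonde
identity gives
\[
\Theta=\frac{(-1)^n}{a^{2n}|(\theta)_n|^2}\sum_{j=0}^n
\frac{(\theta)_j(\bar\theta)_{n-j}}{j!\,(n-j)!}
=\frac{(-1)^n}{n!\,a^n}\prod_{j=0}^{n-1}\frac{2\re b+ja}{|b+ja|^2}.
\]
Since $0<a\le C|q|$ and $c|q|\le\re b\le|b|\le C|q|$, we have
$|\Theta|\ge c|q|^{-2n}$. Hence
\[
c|q|^{-2n}\le Ce^{-cK|q|}.
\]
As $|q|$ is bounded away from zero, this fails for every $q$ once $K$ is large
enough. Steps 3 and 4 contradict each other, and (\ref{main}) is proved.

\section{Systems with a potential}

The result extends to symmetries that exist only at certain energies. {\it If
the metric is not of Liouville type, then for each $k$ there are only finitely
many $E\in\mathbb C$ at which $L_E$ has a nonconstant reduced symmetry of order
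at most $k$.}

Indeed, subtract a constant so that $c_0$ has mean zero. Prescribe the $2k$
means of the other $c_l$, and invert $D_1$ or $D_2$ on the nonconstant part of
the right sides of (\ref{tri}). This defines an operator $P$, linear in the
means and polynomial in $E$, and every symmetry is of this form. The condition
$L_EP\equiv0$ is a system of linear equations for the means, with coefficients
polynomial in $E$. If it has a nonzero solution for infinitely many $E$, all its
minors of size $2k$ vanish identically. It then has a nonzero polynomial
solution, which gives symmetries $\sum E^jP_j$ at all levels. The operator
$\sum P_jH^j$ lies in $\cA$ and is not a polynomial in $H$, contrary to
(\ref{main}).

Now consider (\ref{pot}) with $V$ smooth and real. {\it Suppose that for
infinitely many $\hbar>0$ the operator $H_\hbar$ commutes with an operator of
order at most $k$ that is not a polynomial in $H_\hbar$. Then, after a rotation,}
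\be\label{seppot}
\Lambda=\lambda_1(x)+\lambda_2(y),\qquad
V=\frac{V_1(x)+V_2(y)}{\lambda_1(x)+\lambda_2(y)} .
\ee

To prove this, fix a small real $t\ne0$, so that
$\tilde\Lambda=\Lambda(1-tV)$ is positive. Then
\[
\Lambda(H_\hbar-t^{-1})=\hbar^2(D_1D_2-E\tilde\Lambda),\qquad E=1/(t\hbar^2).
\]
Expand the commuting operator in powers of $H_\hbar-t^{-1}$, with reduced
coefficients on the left. Subtract the initial constant terms and cancel the
common factor on the right. The first nonconstant coefficient is then seen to be
a symmetry of $D_1D_2-E\tilde\Lambda$. This happens for infinitely many $E$, so
$\tilde\Lambda$ is of Liouville type. For all but countably many $t$, no Fourier
coefficient cancels in $\Lambda-t\Lambda V$. Hence the spectra of $\Lambda$ and
$\Lambda V$ lie on the same two orthogonal lines, which is (\ref{seppot}).

Conversely, for (\ref{seppot}) the operator
$\hbar^2\partial_y^2-V_2+\lambda_2H_\hbar$ commutes with $H_\hbar$ for every
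$\hbar$. Taking the union over $k$, we see that a nonseparable system can be
quantum integrable for at most countably many $\hbar$.

\section{Conclusion}

We have determined all differential operators commuting with the Laplacian of an
arbitrary smooth metric on the two-torus. Nontrivial ones exist only for
Liouville metrics, and they are generated by operators of order one and two. The
classical constants of degree at most two are known \cite{Kol,BMMT}, and they
are exactly the combinations of symbols of these operators. So a homogeneous
polynomial constant of the motion can be quantized if and only if it is a
polynomial in constants of degree at most two. This answers Problem 7.11 of
\cite{BMMT} for geodesic flows on the torus.

On an orientable surface of genus at least two, every polynomial constant is a
polynomial in the Hamiltonian \cite{Kol}, and induction on the order gives
$\cA=\mathbb C[H]$. Nonorientable surfaces lift to their double covers. Hence a
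closed surface with infinite fundamental group and a quantum integrable
Laplacian is a Liouville torus, or a Klein bottle covered by one. Our argument
does not treat the sphere or the projective plane. With a potential, it does not
exclude integrability at a countable set of exceptional values of $\hbar$.

\begin{thebibliography}{99}
\bibitem{KD} V.~V.~Kozlov and N.~V.~Denisova, Polynomial integrals of geodesic
flows on a two-dimensional torus, Mat. Sb. {\bf 185}, no.~12, 49 (1994).
\bibitem{KMS} D.~V.~Kosygin, A.~A.~Minasov and Ya.~G.~Sinai, Statistical
properties of the spectra of Laplace--Beltrami operators on Liouville surfaces,
Russian Math. Surveys {\bf 48}, no.~4, 1 (1993).
\bibitem{MT} V.~S.~Matveev and P.~J.~Topalov, Quantum integrability of
Beltrami--Laplace operator as geodesic equivalence, Math. Z. {\bf 238}, 833
(2001).
\bibitem{BKF} A.~V.~Bolsinov, V.~V.~Kozlov and A.~T.~Fomenko, The Maupertuis
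principle and geodesic flows on the sphere arising from integrable cases in the
dynamics of a rigid body, Russian Math. Surveys {\bf 50}, 473 (1995).
\bibitem{BM} M.~Bialy and A.~E.~Mironov, Cubic and quartic integrals for
geodesic flow on 2-torus via a system of the hydrodynamic type, Nonlinearity
{\bf 24}, 3541 (2011).
\bibitem{BMMT} A.~Bolsinov, V.~S.~Matveev, E.~Miranda and S.~Tabachnikov, Open
problems, questions and challenges in finite-dimensional integrable systems,
Philos. Trans. Roy. Soc. A {\bf 376}, 20170430 (2018); arXiv:1804.03737.
\bibitem{Osh} T.~Oshima, Completely integrable systems associated with classical
root systems, SIGMA {\bf 3}, 061 (2007).
\bibitem{Kol} V.~N.~Kolokoltsov, Geodesic flows on two-dimensional manifolds
with an additional first integral that is polynomial in the velocities, Math.
USSR Izv. {\bf 21}, 291 (1983).
\bibitem{FKT} J.~Feldman, H.~Kn\"orrer and E.~Trubowitz, There is no
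two-dimensional analogue of Lam\'e's equation, Math. Ann. {\bf 294}, 295 (1992).
\bibitem{Cal} F.~Calogero, One-dimensional many-body problems with pair
interactions whose exact ground-state wave function is of product type, Lett.
Nuovo Cimento {\bf 13}, 507 (1975).
\bibitem{Sie} C.~L.~Siegel, \"Uber einige Anwendungen diophantischer
Approximationen, Abh. Preuss. Akad. Wiss. Phys.-Math. Kl., no.~1 (1929).
\bibitem{Tan} K.~Taniguchi, On the symmetry of commuting differential operators
with singularities along hyperplanes, arXiv:math-ph/0309011.
\bibitem{KT} V.~V.~Kozlov and D.~V.~Treshchev, Polynomial integrals of
Hamiltonian systems with exponential interaction, Math. USSR Izv. {\bf 34}, 555
(1990).
\end{thebibliography}

\end{document}
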